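\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\supp{\operatorname{supp}}
\newcommand\HS{\mathrm{HS}}
\newcommand\Pres{\mathcal P}
\newcommand\eps{\varepsilon}
\newcommand\FT{\mathsf T}
\title{Resonances near the real axis in chaotic scattering without a pressure condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We bound the number of resonances in a strip for an arbitrary hyperbolic trapped set, in any
dimension, with no pressure, pinching or domination assumption. Above half the classical escape
rate, our exponent is strictly smaller than the fractal Weyl exponent. It is negative above the
pressure line, and it equals Dyatlov's exponent in constant curvature. We deduce that the resolvent
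is polynomially bounded in the strip up to an operator of small rank, and we bound it at most real
energies.
\end{abstract}

\section{Introduction}

Let $(X,g)$ be a connected Riemannian manifold of dimension $d\ge2$ which is Euclidean or hyperbolic
near infinity. Put $P=-h^2\Delta$ in the first case and $P=-h^2\Delta-h^2(d-1)^2/4$ in the second.
The cutoff resolvent $\chi R_+(z;h)\chi=\chi(P-z)^{-1}\chi$ continues meromorphically from
$\Im z>0$ across the positive real axis, and its poles are the \emph{resonances}. Let $\Phi^t$ be the
Hamiltonian flow of $p=|\xi|^2$, and let $K\subset S^*X$ be the union of its bounded orbits. We assume
throughout that $K$ is a non-empty hyperbolic set.

Ingremeau \cite{Ing} proved that, in non-positive curvature, distorted plane waves are locally
bounded and have a single semiclassical measure, provided that
\begin{equation}\label{gap}
\|\chi R_+(z;h)\chi\|\le h^{-\alpha}\quad\text{for }\Re z\text{ near }1\text{ and }\Im z\ge-\gamma h,
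\end{equation}
with some $\alpha,\gamma>0$. Zworski \cite[Conjecture 3]{Zwo17} conjectured that every hyperbolic
trapped set has such a resonance-free strip. Numerical experiments \cite{LSZ} also suggest that the
decay rates $-\Im z/h$ accumulate at half the classical escape rate. Our purpose is to prove density
versions of these two predictions which hold for every hyperbolic trapped set.

\subsubsection*{Resonances in a strip}
Let $\mathcal N_h(\gamma)$ be the number of resonances, counted with multiplicity, in
\[
\mathcal D_h(\gamma)=\{z:\ |\Re z-1|\le h,\ -\gamma h\le\Im z\le0\}.
\]
Write $2\nu+1$ for the upper Minkowski dimension of $K$, $\lambda\le\Lambda$ for the smallest and
largest expansion rates on $K$, and $\Pres(s)$ for the topological pressure (see
Section~\ref{s:dyn}). The classical escape rate is $|\Pres(1)|$.

\begin{theorem}\label{th:main}
Suppose that $K$ is hyperbolic. For all $\gamma\ge0$ and $\eps>0$, and for $h$ small enough,
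$\mathcal N_h(\gamma)\le h^{-m(\gamma)-\eps}$, where
\begin{equation}\label{m}
m(\gamma)=\min\Big\{\nu,\quad \nu+\frac{2\gamma+\Pres(1)}{\Lambda},\quad
\frac{2\gamma+2\Pres(1/2)}{\lambda}\Big\}.
\end{equation}
\end{theorem}

The first exponent is the known fractal Weyl bound \cite{Sjo,SZ,DD}. The second shows that, whenever
$\gamma<|\Pres(1)|/2$, the number of resonances is smaller than that bound by a power of $h$.

The third exponent is negative when $\gamma<-\Pres(1/2)$. There are then no resonances, which is the
theorem of Nonnenmacher and Zworski \cite{NZ}. It remains useful when the pressure condition
$\Pres(1/2)<0$ fails. For instance, if $\Pres(1/2)=0$, only $h^{-\eps}$ resonances lie in a thin
enough strip, and the resolvent is $O(h^{-1-\eps})$ at most energies (Corollary~\ref{cor}).

On a convex co-compact hyperbolic manifold whose limit set has dimension $\delta_X$, we have
$\nu=\delta_X$, $\lambda=\Lambda=2$ and $\Pres(s)=2\delta_X-2s(d-1)$. The last two exponents then both
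equal $\gamma+2\delta_X-(d-1)$, and we recover the bound of Dyatlov \cite{Dya}.

\subsubsection*{What remains open}
Theorem~\ref{th:main} falls short of Zworski's conjecture. It limits the number of resonances which
can violate \eqref{gap}, but does not exclude them. In particular, we neither obtain a polynomial
resolvent bound at every real energy, nor remove hypothesis \eqref{gap} from \cite{Ing}.

\subsubsection*{Relation to other works}
Resonance-free strips without the pressure condition were obtained in dimension two
\cite{BD,Vac24}, and for real or complex hyperbolic manifolds under conditions on the limit set
\cite{Coh,Cun}. The first improvement of the fractal Weyl bound in a strip is due to Naud \cite{Nau},
for hyperbolic surfaces. Dyatlov \cite{Dya} treated hyperbolic manifolds of any dimension. Vacossin
\cite{Vac23} treated convex obstacles and open maps in dimension two, using coherent states. Dyatlov
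and Galkowski \cite{DGa} gave bounds for general trapping in terms of the volume of trajectories which
survive up to the Ehrenfest time, but these do not recover the improvement of \cite{Dya}. To our
knowledge, the last two bounds in \eqref{m} are new in variable curvature when $d\ge3$.

From these works we take the reduction to a determinant and to a Hilbert--Schmidt norm, and from
\cite{Vac23} the use of coherent states. The difficulty in higher dimension is that the stable and
unstable foliations are only H\"older continuous, and that each direction has its own Ehrenfest time.
We avoid any calculus adapted to these foliations. We lift the propagator to a kernel on the set of
coherent states. The pressure controls the spectral radius of the associated non-negative kernel,
rather than its norm, so we conjugate by a Perron--Frobenius weight before taking the Hilbert--Schmidt
norm. This rescaling is classical for non-negative matrices. Its advantage here is that the weight
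need not be a symbol, or even continuous.

\subsubsection*{Structure of the paper}
Section~\ref{s:2} lists our assumptions, states the main estimate, and derives Theorem~\ref{th:main}
and the resolvent bounds from it. Section~\ref{s:3} is about pseudo-orbits. The main estimate is
proved in Section~\ref{s:4}. Appendix~\ref{app} collects what we need on coherent states.

\section{Assumptions and statement of the results}\label{s:2}

\subsection{The geometry near infinity}
Outside a compact set, $X$ is either the exterior of a Euclidean ball, or conformally compact with
curvature $-1$. We use only the following two known properties.

\medskip\noindent\textbf{(I1)} There is a smooth proper function $F$ on $X$, bounded below, such that
along any geodesic, $F\ge-1$ and $\dot F=0$ imply $\ddot F>0$. In particular, $K$ lies over
$\{F<-1\}$. Near infinity, one takes $F=|x|-R$, or $F=-\log b-R$ with $b$ a boundary defining function,
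where $R$ is large.

\medskip\noindent\textbf{(I2)} For any $C_0$ and small $h$, there are operators $Q_\infty(z)$ and
$C_\infty(z)$, holomorphic in $|z-1|\le C_0h$, which act on $L^2$ functions compactly supported in
$\{F\ge0\}$ and satisfy
\[
(P-z)Q_\infty=I-C_\infty .
\]
Their cutoff norms are $O(h^{-C})$, and $Q_\infty$ maps into the domain of $P$ when $\Im z>0$. The
range of $C_\infty$ is supported in $\{F\le-1/2\}$. Finally, $C_\infty$ is $O(h^\infty)$ on functions
microlocalized in a fixed compact subset of $\{F\ge0,\ H_pF>0\}$.

\medskip
In the Euclidean case, $Q_\infty$ is the free outgoing resolvent multiplied by $1-\chi_0$, where
$\chi_0$ is supported in $\{F<-1/2\}$ and equals $1$ near the non-Euclidean part of $X$. In the
hyperbolic case, $Q_\infty=(P-iV-z)^{-1}$, where $V\ge0$ is supported in $\{F<-1/2\}$ and is positive
on $\{F\le-1\}$. Then (I2) consists of the non-trapping estimate and the semiclassically outgoing
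property; see \cite{Vas} and \cite[\S4]{DV}.

The multiplicity of a resonance is the rank of the residue of $\chi R_+\chi$. By unique continuation,
it does not depend on $\chi\ne0$.

\subsection{The classical dynamics}\label{s:dyn}
Hyperbolicity means that over $K$ there is a continuous invariant splitting
$T(S^*X)=\mathbb RH_p\oplus E^+\oplus E^-$, with $E^+$ exponentially expanded and $E^-$ exponentially
contracted. The sum $E^+\oplus E^-$ is the kernel of the contact form. We set
\[
\lambda=\lim_{t\to\infty}\frac1t\log\inf_{v\in E^+,\,|v|=1}|d\Phi^tv|,\qquad
\Lambda=\lim_{t\to\infty}\frac1t\log\sup_{v\in E^+,\,|v|=1}|d\Phi^tv| .
\]
By time reversal, $E^-$ has the same rates in negative time. Let
$J_t(\sigma)=|\det d\Phi^t|_{E^+_\sigma}|$.

A set $\mathcal S\subset K$ is $(\eps_1,t)$-separated if the orbits of any two of its points are more
than $\eps_1$ apart at some time in $[0,t]$. If $\mathcal S$ is maximal, every orbit in $K$ stays
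within $\eps_1$ of the orbit of some point of $\mathcal S$ during $[0,t]$. The pressure is
\[
\Pres(s)=\lim_{\eps_1\to0}\limsup_{t\to\infty}\frac1t\log\sup_{\mathcal S}
\sum_{\sigma\in\mathcal S}J_t(\sigma)^{-s},
\]
and $\Pres(1)<0$ by \cite{BR}. The supremum increases as $\eps_1$ decreases. Hence, for any
$\eps,\eps_1>0$, all $(\eps_1,t)$-separated sets satisfy
\begin{equation}\label{pressure}
\sum_{\sigma\in\mathcal S}J_t(\sigma)^{-s}\le C_{\eps,\eps_1,s}\,e^{t(\Pres(s)+\eps)}.
\end{equation}

\subsection{Statement of the results}
Everything will follow from the next theorem. We write $T=|\log h|$.

\begin{theorem}\label{th:HS}
Let $\gamma\ge0$, $\eps>0$ and $\chi_*\in C_c^\infty(X)$. For $\Gamma$ large enough, there is
$\alpha>0$ such that the following holds for small $h$ on the disc
\[
\Omega_h=\{|z-z_0|\le(\Gamma+\gamma)h\},\qquad z_0=1+i\Gamma h .
\]
There is a holomorphic family $A(z)$ of Hilbert--Schmidt operators on an auxiliary Hilbert space, and
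there are holomorphic families $B_0,B_1,B_2$ of norm at most $h^{-\alpha}$, such that:
\begin{enumerate}
\item $\chi_*R_+(z;h)\chi_*=B_0(z)+B_1(z)(I-A(z))^{-1}B_2(z)$;
\item $\|A(z_0)\|_{\HS}\le1/2$;
\item for each $z\in\Omega_h$, there is an operator $W$ with $\|W^{\pm1}\|\le h^{-\alpha}$ and
$\|WA(z)W^{-1}\|_{\HS}^2\le h^{-m(\gamma)-\eps}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof that Theorem \ref{th:HS} implies Theorem \ref{th:main}]
Apply Theorem~\ref{th:HS} with $\gamma+\eps$ in place of $\gamma$. Take $\Gamma$ so large that
$\mathcal D_h(\gamma)$ lies in the disc $|z-z_0|\le(\Gamma+\gamma+\eps/2)h$. Put
$L_h=h^{-m(\gamma+\eps)-\eps}$. If $L_h<1$, then $I-A(z)$ is invertible on $\Omega_h$ and there are no
resonances.

Otherwise, let $D(z)=\det_2(I-A(z))$ be the regularized determinant \cite[Chapter 9]{Sim}. It is
holomorphic and invariant under conjugation. Therefore $\log|D|\le L_h/2$ on $\Omega_h$, while
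$|D(z_0)|\ge1/C$. By Jensen's formula, $D$ has at most $CL_h$ zeros in the smaller disc.

Near a zero $z_1$, the Gohberg--Sigal factorization \cite[Appendix C]{DZ} writes $(I-A(z))^{-1}$ as a
holomorphic family plus terms $(z-z_1)^{-k_j}\Pi_j(z)$. Each $\Pi_j$ is a holomorphic product of a
vector and a covector, and $\sum k_j$ is the order of the zero. So the residue of $\chi_*R_+\chi_*$
has rank at most this order, and $\mathcal N_h(\gamma)\le CL_h$. The theorem follows, since $m$ is
continuous and $\eps$ is arbitrary.
\end{proof}

\begin{corollary}\label{cor}
Let $\chi_*\in C_c^\infty(X)$ and $\eps>0$. The following holds for small $h$.
\begin{enumerate}
\item For each $\gamma\ge0$ there is $\alpha$ such that, at every $z\in\mathcal D_h(\gamma)$ which is
not a resonance, $\chi_*R_+(z;h)\chi_*$ is the sum of an operator of norm at most $h^{-\alpha}$ and an
operator of rank at most $h^{-m(\gamma)-\eps}$.
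\item Let $m_0=\max(m(0),0)$. For all $E\in[1-h,1+h]$ outside a set of measure at most $h^{1+\eps}$,
\[
\|\chi_*R_+(E;h)\chi_*\|\le h^{-1-2m_0-4\eps}.
\]
\end{enumerate}
\end{corollary}

The first statement says that \eqref{gap} always holds modulo an operator of small rank. In the
second, the exponent is governed by the trapped set, unlike in the general bounds of \cite{LSW}.

\begin{proof}
1. We keep the notation of the previous proof. The singular value decomposition gives
$WAW^{-1}=A_1+A_2$, with $\|A_1\|\le1/2$ and $\operatorname{rank}A_2\le4L_h$. The operators
$(I-A_1-A_2)^{-1}$ and $(I-A_1)^{-1}$ differ by an operator of rank at most $4L_h$. The claim follows
after decreasing $\eps$.

2. We use the maximum principle, as in \cite{TZ,LSW}. Put $L=h^{-m_0-\eps}$. Apply
Theorem~\ref{th:HS} with $\gamma>0$ so small that the bound in its third part is at most $L$. Take
$\Gamma$ so large that $[1-h,1+h]$ lies in the disc $|z-z_0|\le(\Gamma+\gamma/4)h$.

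The function $D$ has at most $CL$ zeros $z_j$ in $|z-z_0|\le(\Gamma+3\gamma/4)h$. Dividing by them and
using the Borel--Carath\'eodory inequality, we get
\[
|D(z)|\ge e^{-CL}\prod_j\frac{|z-z_j|}{Ch}\qquad\text{for }|z-z_0|\le(\Gamma+\gamma/2)h .
\]
Let $\varrho=h^{1+\eps}/(C'L)$ with $C'$ large, and discard the energies within $2\varrho$ of some
$z_j$. They form a set of measure at most $h^{1+\eps}$.

Let $E$ be one of the remaining energies. For a Hilbert--Schmidt operator $A$, Carleman's inequality
reads $\|(I-A)^{-1}\|\le e^{(1+\|A\|_{\HS}^2)/2}/|\det_2(I-A)|$. We apply it to $WAW^{-1}$, and obtain
$\log\|\chi_*R_+\chi_*\|\le CLT$ on the rectangle
\[
|\Re z-E|\le\varrho,\qquad -\varrho\le\Im z\le\varrho/(LT).
\]
On the top side, self-adjointness gives $\|\chi_*R_+\chi_*\|\le CLT/\varrho$. Seen from $E$, the other
three sides have harmonic measure $O(1/(LT))$. By subharmonicity,
$\|\chi_*R_+(E;h)\chi_*\|\le CLT/\varrho\le h^{-1-2m_0-4\eps}$.
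\end{proof}

\section{Facts from classical dynamics}\label{s:3}

Fix a small $\eta>0$, and put $r=h^{1/2-\eta}$. The notation $a\lesssim b$ means $a\le CT^Cb$ for some
$C$ independent of $h$. We also fix a large compact subset of $T^*X$.

A \emph{chain} is a sequence $(\rho_k,t_k)_{0\le k\le n}$, with $n=O(T)$ and all $\rho_k$ in this
compact set, such that
\[
t_0=0,\quad t_{k+1}-t_k\in[1,2],\quad |p(\rho_k)-1|\le T^2r,\quad
d(\rho_{k+1},\Phi^{t_{k+1}-t_k}\rho_k)\le r .
\]
Normalizing the momenta moves each point by $\lesssim r$. We may therefore regard a chain as a sequence
in $S^*X$ with jumps $\lesssim r$.

For $\sigma\in K$, the map $(u,v)\mapsto\exp_{\Phi^u\sigma}v$, with $v\in E^+\oplus E^-$ small, gives
local coordinates along the orbit of $\sigma$. These coordinates are smooth, uniformly in $\sigma$.

\begin{lemma}\label{l:hyp}
Let $0<\lambda'<\lambda$. There is $\eps_0>0$ with the following property. Consider a chain, a point
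$\sigma\in K$, and real numbers $u_k'$ such that
\[
d(\rho_k,\Phi^{u_k'}\sigma)\le\eps_0,\qquad |u'_{k+1}-u'_k-(t_{k+1}-t_k)|\le\eps_0 .
\]
Let $(u_k,v_k)$ be the coordinates of $\rho_k$, with $u_k$ close to $u'_k$. Then
\[
|v_k|\lesssim r+e^{-\lambda'k}|v_0|+e^{-\lambda'(n-k)}|v_n|,\qquad
|u_{k+1}-u_k-(t_{k+1}-t_k)|\lesssim r+|v_k| .
\]
\end{lemma}

\begin{proof}
By Taylor's formula, $u_{k+1}=u_k+t_{k+1}-t_k$ and $v_{k+1}=d\Phi^{u_{k+1}-u_k}v_k$, up to errors
bounded by $CT^Cr+C|v_k|^2$. This gives the second inequality.

For the first, solve for the $E^-$ component forwards from $k=0$, and for the $E^+$ component
backwards from $k=n$. If $\lambda'<\lambda''<\lambda$ and $\eps_0$ is small, this yields
\[
|v_k|\le Ce^{-\lambda''k}|v_0|+Ce^{-\lambda''(n-k)}|v_n|
+C\sum_ie^{-\lambda''|k-i|}\big(T^Cr+\eps_0|v_i|\big).
\]
Divide by $T^Cr+e^{-\lambda'k}|v_0|+e^{-\lambda'(n-k)}|v_n|$ and take the maximum over $k$. The term
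containing $\eps_0$ is absorbed when $\eps_0$ is small.
\end{proof}

\begin{lemma}\label{l:shadow}
For every chain, there is $\sigma\in K$ such that $d(\rho_k,\Phi^{t_k}\sigma)\lesssim r$ whenever
$T/\lambda'\le k\le n-T/\lambda'$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be a neighborhood of $K$. By compactness and the definition of $K$, there is $n_0$
such that, for small $h$, we have $\rho_k\in\mathcal V$ when $n_0\le k\le n-n_0$. The points of $K$
nearest to these $\rho_k$ form a pseudo-orbit in $K$, whose jumps are small if $\mathcal V$ is small.

The set $K$ is locally maximal. So the shadowing theorem \cite[Chapter 5]{FH} provides $\sigma\in K$
and $u'_k$ satisfying the hypotheses of Lemma~\ref{l:hyp} on this range of indices. For
$T/\lambda'\le k\le n-T/\lambda'$, that lemma gives $|v_k|\lesssim r$, and shows that $u_k-t_k$ varies
by $\lesssim r$. It remains to move $\sigma$ along its orbit.
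\end{proof}

\begin{lemma}\label{l:short}
Let $c'<1/\Lambda$, and let $\eta$ be small enough in terms of $c'$. Let $\delta>0$ be small. Consider
a chain with $n\le c'T$ and $|t_k-k|\le\delta$ for all $k$. Suppose that $\sigma\in K$ and $t$ satisfy
\[
|t-n|\le\delta,\qquad d(\rho_0,\sigma)\lesssim r,\qquad d(\rho_n,\Phi^t\sigma)\lesssim r .
\]
Then, for small $h$, we have $d(\rho_k,\Phi^k\sigma)\le C\delta$ for all $k$.
\end{lemma}

\begin{proof}
Choose $\Lambda'>\Lambda$ and $\eta$ with $\Lambda'c'/2<1/2-\eta$. For some fixed large $k_0$, we have
$\|d\Phi^{\pm s}\|\le e^{\Lambda's}$ near $K$ when $k_0\le s\le k_0+1$. Iterating from the two ends of
the chain, we get for $k\le n/2+1$
\[
d(\rho_k,\Phi^{t_k}\sigma)+d(\rho_{n-k},\Phi^{t-t_n+t_{n-k}}\sigma)\lesssim re^{\Lambda'k}.
\]
The right-hand side is bounded by a positive power of $h$, which also justifies the iteration near
$K$. The times which appear differ from $k$ and $n-k$ by at most $3\delta$.
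\end{proof}

\section{Proof of Theorem \ref{th:HS}}\label{s:4}

Let $U(t)=e^{-itP/h}$. We will use the propagator up to time $N=cT+O(1)$, where $c\in(0,2/\lambda]$
depends on which of the three exponents we wish to reach. Given $\eps$ and $c$, we choose the other
parameters in the following order.
\begin{itemize}
\item $\lambda'<\lambda$ is close to $\lambda$.
\item $\eps_1\le\eps_0$ is so small that $\log J_1$ varies by at most $\eps$ between points of $K$ at
distance at most $\eps_1$.
\item $\delta>0$ is much smaller than $\eps_1$.
\item $\ell$ is an even integer with $c/\ell<c_0$, where $c_0$ comes from Lemma~\ref{l:disp}. We put
$\tau=\lceil cT/\ell\rceil$ and $N=\ell\tau$.
\item $\eta\le\eps/(2d\ell+10)$ is small. When $c<1/\Lambda$, we require that Lemma~\ref{l:short}
apply to chains of length $N$.
\end{itemize}
All estimates are uniform in $z\in\Omega_h$, where $|e^{iNz/h}|\le e^{\gamma N}$. In exponents,
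$O(\eps)$ denotes a quantity bounded by $\eps$ times a constant depending only on $(X,g)$ and $\gamma$.

\subsection{A parametrix}
Choose $\chi,\chi_1\in C_c^\infty(X;[0,1])$ with $\chi=1$ on $\{F\le0\}$ and $\chi_1=1$ on
$\supp\chi$. We take $\chi_1$ supported so close to $\{F\le0\}$ that, for $\rho$ over $\supp\chi_1$
with $1/2\le p(\rho)\le2$, and for $s\in[1,2]$,
\begin{equation}\label{out}
F(\Phi^s\rho)\ge0\ \Longrightarrow\ H_pF(\Phi^s\rho)>0 .
\end{equation}
This is possible by compactness. Indeed, by (I1), no geodesic satisfies $F(0)\le0\le F(s)$ and
$\dot F(s)\le0$.

Take $\theta\in C_c^\infty((1,1+\delta))$ with integral $1$, and define
\[
M_s=\chi U(s),\quad M=M_1,\quad \mathcal U(z)=\int\theta(s)e^{isz/h}U(s)\,ds,\quad
\mathcal B(z)=e^{i(N-1)z/h}M^{N-1}\chi\,\mathcal U(z).
\]
The operator $\mathcal U(z)$ is a Schwartz function of $(P-1)/h$, uniformly in $z$.

We use the coherent states $\varphi_a$, $a\in\mathcal A$, their centers $\rho_a$, and the transform
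$\FT:L^2(X)\to L^2(\mathcal A)$ of Appendix~\ref{app}. Let $\mathsf m_s$ be the kernel
$\langle M_s\varphi_a,\varphi_{a'}\rangle$, replaced by $0$ when $d(\rho_{a'},\Phi^s\rho_a)>r$. By
\eqref{W2}, it differs from the contraction $\FT M_s\FT^*$ by $O(h^\infty)$. Using \eqref{W1}, we
obtain by induction on $k\le N$, when $|p(\rho_a)-1|\le1/10$,
\begin{equation}\label{lift}
\begin{aligned}
M^{k-1}M_s\varphi_a&=\FT^*\big[(\mathsf m_1^{k-1}\mathsf m_s)(\cdot,a)\big]+O(h^\infty),\\
\langle M^{k-1}M_s\varphi_a,\varphi_{a'}\rangle&=(\mathsf m_1^{k-1}\mathsf m_s)(a',a)+O(h^\infty).
\end{aligned}
\end{equation}
By \eqref{W2} again, $\mathcal U(z)\varphi_a=O(h^\infty)$ when $|p(\rho_a)-1|>r$. Consequently, if $f$
is supported in $\supp\chi_1$, the functions $M^k\chi\,\mathcal U(z)f$ with $k<N$ are uniformly
microlocalized near $\{p=1\}$.

Let $\tilde\chi\in C_c^\infty(X)$ equal $1$ near $\supp\chi_*$ and on the $10$-neighborhood of
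$\supp\chi_1$. Put $\mathcal H=L^2(\supp\tilde\chi)$ and
\[
S_s=\tilde\chi\,\frac ih\int_0^se^{itz/h}U(t)\,dt+e^{isz/h}Q_\infty\tilde\chi(1-\chi)U(s),
\qquad s\in[1,2].
\]
Suppose that $v$ is microlocalized over $\supp\chi_1$ and in $\{2/3\le p\le3/2\}$. By Egorov's
theorem, \eqref{out} and (I2),
\begin{equation}\label{step}
(P-z)S_sv=\tilde\chi v-e^{isz/h}M_sv+O(h^\infty),
\end{equation}
with an error belonging to $\mathcal H$.

Let $G=\chi_1+C_\infty(1-\chi_1)$. Its range is supported in $\supp\chi_1$, and
\[
G\chi=\chi,\qquad (P-z)Q_\infty(1-\chi_1)=I-G .
\]
Take $\psi\in C_c^\infty((2/3,3/2))$ equal to $1$ near $1$, and define on $\mathcal H$
\begin{multline*}
Q=Q_\infty(1-\chi_1)+\Big(\tilde\chi(P-z)^{-1}(1-\psi(P))+\int\theta(s)S_s\,ds\ \psi(P)\\
+\sum_{k=0}^{N-2}e^{ikz/h}S_1M^k\chi\,\mathcal U(z)\Big)G .
\end{multline*}
The operator $(P-z)^{-1}(1-\psi(P))$ is pseudolocal, and $\mathcal U(z)(1-\psi(P))=O(h^\infty)$. By
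\eqref{step}, the sum telescopes, and $(P-z)Q=I-\mathcal BG+O(h^\infty)$. Inserting \eqref{W1}, we find
\[
(P-z)Q=I+E-\mathcal B\FT^*\FT G,\qquad \|E(z)\|_{\mathcal H\to\mathcal H}=O(h^\infty),
\]
where all terms are holomorphic in $z$.

Set $Y=(I+E)^{-1}\mathcal B\FT^*$ and $A=\FT GY$. Since $G\mathcal B=\mathcal B$ and
$\|\FT\|_{\HS}=O(h^{-d/2})$,
\begin{equation}\label{Ab}
A=\FT\mathcal B\FT^*+O_{\HS}(h^\infty).
\end{equation}
We have $\|\mathcal B(z_0)\|\le Ce^{-\Gamma N}$, so the second part of Theorem~\ref{th:HS} holds when
$\Gamma$ is large. Near $z_0$, we have on $\mathcal H$
\[
R_+=Q\big(I+Y(I-A)^{-1}\FT G\big)(I+E)^{-1}.
\]
The first part follows by meromorphic continuation. It remains to prove the third part for the kernel
of $\FT\mathcal B\FT^*$, namely
\[
\mathsf b(a',a)=\langle\mathcal B(z)\varphi_a,\varphi_{a'}\rangle,\qquad|\mathsf b|\le Ce^{\gamma N}.
\]
The operator $W$ will be a multiplication operator on $L^2(\mathcal A)$. As $W^{\pm1}$ is polynomially
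bounded, the error in \eqref{Ab} plays no role.

\subsection{Reduction to the trapped set}
A \emph{link} from $a$ to $a'$ is a chain of $N$ steps from $\rho_a$ to $\rho_{a'}$, whose first step
lasts a time $s\in[1,1+\delta]$ and whose other steps last a time $1$. We write $a\to a'$ if there is
such a link. By \eqref{lift}, $\mathsf b(a',a)=O(h^\infty)$ unless $a\to a'$.

Fix an integer $j_1$, independent of $h$, with $j_1N\ge T/\lambda'$. Let $n_+(a)$ be the largest
$j\le j_1$ such that $j$ consecutive links start from $a$. Let $n_-(a)$ be the largest $j\le j_1$ such
that $j$ consecutive links end at $a$. These functions are upper semicontinuous. Put
\[
\mathcal C=\{a:\ n_+(a)=n_-(a)=j_1\}.
\]
A chain made of links, with both endpoints in $\mathcal C$, extends by $j_1$ links on each side.
Lemma~\ref{l:shadow} therefore gives $\sigma\in K$ such that
\begin{equation}\label{shadowed}
d(\rho_k,\Phi^{t_k}\sigma)\lesssim r\quad\text{along the whole chain.}
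\end{equation}
In particular, $d(\rho_a,K)\lesssim r$ for $a\in\mathcal C$. By the definition of $\nu$,
\begin{equation}\label{volC}
|\mathcal C|\le h^{-\nu-1/2-O(\eps)} .
\end{equation}
Likewise, the set of $a$ such that $\rho_a$ is at distance $\lesssim r$ from a given orbit segment of
bounded length has measure
\begin{equation}\label{tube}
\lesssim h^{-d}r^{2d-1}\le h^{-1/2-\eps}.
\end{equation}

On $\mathcal C\times\mathcal C$, let $\mathsf q(a',a)=|\mathsf b(a',a)|^2$ if $a\to a'$, and
$\mathsf q(a',a)=0$ otherwise. For a positive function $w$ on $\mathcal C$, put
\[
\mathcal I(w)=\iint_{\mathcal C\times\mathcal C}\frac{w(a')^2}{w(a)^2}\,\mathsf q(a',a)\,da'\,da .
\]

\begin{lemma}\label{l:red}
Suppose that $h^{C_1}\le w\le h^{-C_1}$. For every $L>0$, there is a function $W$ on $\mathcal A$, with
$W^{\pm1}$ polynomially bounded, such that $\|W\mathsf bW^{-1}\|_{\HS}^2\le\mathcal I(w)+O(h^L)$.
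\end{lemma}

\begin{proof}
If $a\to a'$, then $n_-(a')\ge\min(n_-(a)+1,j_1)$ and $n_+(a)\ge\min(n_+(a')+1,j_1)$. Hence $n_--n_+$
increases by at least $1$ from $a$ to $a'$, unless both points belong to $\mathcal C$. Extend $w$ by
$1$ outside $\mathcal C$, and take $W=h^{L'(n_--n_+)}w$ with $L'$ large. The linked pairs outside
$\mathcal C\times\mathcal C$ contribute $O(h^L)$, and the pairs which are not linked contribute
$O(h^\infty)$.
\end{proof}

\subsection{A bound on the kernel}
We say that $\sigma\in K$ \emph{connects} $a$ to $a'$ if, for some $s_\sigma\in[1,1+\delta]$,
\[
d(\rho_a,\sigma)\lesssim r,\qquad d(\rho_{a'},\Phi^{N-1+s_\sigma}\sigma)\lesssim r .
\]
We say that a link \emph{follows} $\sigma$ if $d(\rho_k,\Phi^k\sigma)\le\eps_1$ for $0\le k\le N$.

\begin{proposition}\label{p:ker}
Let $\Sigma\subset K$ be a finite set of points which connect $a$ to $a'$. Suppose that every link from
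$a$ to $a'$ follows some point of $\Sigma$. Then
\[
|\mathsf b(a',a)|\le h^{1/2-\eps}e^{\gamma N}\sum_{\sigma\in\Sigma}J_N(\sigma)^{-1/2}+O(h^\infty).
\]
\end{proposition}

\begin{proof}
We may assume that $|p(\rho_a)-1|\le r$. Put $a_0=a$ and $a_\ell=a'$. By \eqref{lift}, up to
$O(h^\infty)$,
\[
|\mathsf b(a',a)|\le Ce^{\gamma N}\int|\theta(s)|\,
\big|(\mathsf m_1^{\tau-1}\mathsf m_s)(a_1,a_0)\big|
\prod_{i=1}^{\ell-1}\big|\mathsf m_1^\tau(a_{i+1},a_i)\big|\ ds\,da_1\cdots da_{\ell-1}.
\]
Where the integrand is non-zero, there is a link from $a$ to $a'$ with first step $s$ and with
$\rho_{i\tau}=\rho_{a_i}$. This link follows some $\sigma\in\Sigma$.

Apply Lemma~\ref{l:hyp} with $u'_k=k$. Since $\sigma$ connects $a$ to $a'$, the quantities $|u_0|$,
$|v_0|$, $|v_N|$ and $|u_N-(N-1+s_\sigma)|$ are all $\lesssim r$. The lemma then gives
$|v_k|+|u_k-t_k|\lesssim r$ for every $k$. As $t_N=N-1+s$, we deduce that
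\[
|s-s_\sigma|\lesssim r,\qquad d(\rho_{a_i},\Phi^{i\tau-1+s_\sigma}\sigma)\lesssim r\quad(1\le i<\ell).
\]
For a given $\sigma$, these conditions define a set of measure $\lesssim r\,h^{-2d\ell\eta}$. On this
set, \eqref{lift} and Lemma~\ref{l:disp} bound the $i$-th kernel by
$CJ_\tau(\Phi^{i\tau}\sigma)^{-1/2}$, for $0\le i<\ell$. The product of these bounds is
$C^\ell J_N(\sigma)^{-1/2}$. We conclude by summing over $\Sigma$ and using the choice of $\eta$.
\end{proof}

\subsection{The weight associated with the escape rate}
In this section $c<1/\Lambda$. If $\sigma$ connects $a$ to $a'$, then by Lemma~\ref{l:short} every link
from $a$ to $a'$ follows $\sigma$. Proposition~\ref{p:ker} then gives
\begin{equation}\label{single}
\mathsf q(a',a)\le h^{1-O(\eps)}e^{2\gamma N}J_N(\sigma)^{-1}.
\end{equation}
For $a_0\in\mathcal C$, let $V_0(a_0)=1$ and
\[
V_j(a_0)=\int_{\mathcal C^j}\mathsf q(a_j,a_{j-1})\cdots\mathsf q(a_1,a_0)\,da_1\cdots da_j .
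\]

\begin{lemma}\label{l:paths}
There are $\kappa_0=h^{1/2-O(\eps)}e^{N(2\gamma+\Pres(1))}$ and $C_2$, both independent of $j$, such
that for each fixed $j>2j_1$ and small $h$, we have $V_j\le h^{-C_2}\kappa_0^j$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be a maximal $(\eps_1/2,j(N+1))$-separated set. Where the integrand is non-zero, we
have a chain of $j$ links passing through $\rho_{a_0},\dots,\rho_{a_j}$. By \eqref{shadowed} and the
maximality of $\mathcal S$, there is $\sigma\in\mathcal S$ with $d(\rho_k,\Phi^{t_k}\sigma)\le\eps_1$
for all $k$. By Lemma~\ref{l:hyp}, there is $u=O(1)$ such that
\[
d(\rho_{a_i},\Phi^{u+t_{iN}}\sigma)\lesssim r\qquad\text{for }j_1\le i\le j-j_1 .
\]

Fix $\sigma$. Since $|t_{iN}-iN|\le j$, each of these $a_i$ lies in a set of measure
$\lesssim h^{-1/2-\eps}$ which depends only on $\sigma$ and $i$, by \eqref{tube}. For
$j_1\le i<j-j_1$, the point $\Phi^{u+t_{iN}}\sigma$ connects $a_i$ to $a_{i+1}$. So \eqref{single} gives
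\[
\mathsf q(a_{i+1},a_i)\le C_j\,h^{1-O(\eps)}e^{2\gamma N}J_N(\Phi^{iN}\sigma)^{-1}.
\]
At most $2j_1$ kernels and $2j_1$ variables remain, and we bound their contribution trivially. The
resulting loss is a power of $h$ which does not depend on $j$. Therefore
\[
V_j\le h^{-C_2}\big(h^{1/2-O(\eps)}e^{2\gamma N}\big)^j
\sum_{\sigma\in\mathcal S}J_{j(N+1)}(\sigma)^{-1},
\]
and we conclude with \eqref{pressure}.
\end{proof}

Put $\kappa=h^{-\eps}\kappa_0$, and fix $j_0>\max(2j_1,C_2/\eps)$. Then
$\kappa^{-j_0}V_{j_0}\le1=V_0$. Define
\[
w^2=\sum_{j=0}^{j_0-1}\kappa^{-j}V_j .
\]
This function is at least $1$ and is polynomially bounded. Moreover,
\[
\int_{\mathcal C}\mathsf q(a',a)w(a')^2\,da'=\kappa\sum_{j=1}^{j_0}\kappa^{-j}V_j(a)\le\kappa\,w(a)^2 .
\]
Together with \eqref{volC}, this gives
\begin{equation}\label{first}
\mathcal I(w)\le\kappa|\mathcal C|\le h^{-\nu-c(2\gamma+\Pres(1))-O(\eps)} .
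\end{equation}

\subsection{The weight associated with the pressure at $1/2$}
In this section $c=1/\lambda'$. We put $n=N/2$, so that $e^{-\lambda'n}\le r$. Two points may now be
joined by many different orbits. We will dominate $|\mathsf b|$ by a kernel of rank one.

Let $\mathcal S$ be a maximal $(\eps_1/10,n)$-separated set. A link between two points of $\mathcal C$
has \emph{type} $(\sigma_1,\sigma_2)\in\mathcal S^2$ if
\[
d(\rho_k,\Phi^k\sigma_1)\le\eps_1/4,\qquad d(\rho_{n+k},\Phi^k\sigma_2)\le\eps_1/4\qquad(0\le k\le n).
\]
By \eqref{shadowed}, and since $\delta$ is small, every such link has at least one type. For
$a\in\mathcal C$, let $\mathcal S_+(a)$ be the set of $\sigma_1$ which occur in the types of links
starting from $a$. Let $\mathcal S_-(a)$ be the set of $\sigma_2$ which occur in the types of links
ending at $a$. With $L$ a large constant, put
\[
f_\pm(a)=h^L+\sum_{\sigma\in\mathcal S_\pm(a)}J_n(\sigma)^{-1/2}.
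\]

\begin{lemma}\label{l:rank}
We have
\[
\mathsf q(a',a)\le h^{1-O(\eps)}e^{2\gamma N}f_-(a')^2f_+(a)^2,\qquad
\int_{\mathcal C}f_+f_-\le h^{-1/2-O(\eps)}e^{N\Pres(1/2)} .
\]
\end{lemma}

\begin{proof}
For each type $(\sigma_1,\sigma_2)$ which occurs among the links from $a$ to $a'$, select one link of
that type, and a point $\sigma$ given by \eqref{shadowed} for this link. Then $\sigma$ connects $a$ to
$a'$. Two links of the same type are $\eps_1/2$-close, so all links of this type follow $\sigma$. By the
choice of $\eps_1$,
\[
J_N(\sigma)\ge e^{-\eps N}J_n(\sigma_1)J_n(\sigma_2).
\]
The first inequality now follows from Proposition~\ref{p:ker}. The $O(h^\infty)$ term is absorbed
because $f_\pm\ge h^L$.

For the second inequality, fix $\sigma_1,\sigma_2\in\mathcal S$. Consider the points $a$ with
$\sigma_1\in\mathcal S_+(a)$ and $\sigma_2\in\mathcal S_-(a)$. For each of them, $\rho_a$ is the
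midpoint of a chain of $2n$ steps, made of the second half of one link and the first half of another.
Any two of these chains are $\eps_1/2$-close.

By \eqref{shadowed}, one of these chains is shadowed by an orbit in $K$. Apply Lemma~\ref{l:hyp} to
each of the others, with this orbit. At the midpoint, it gives
$|v_n|\lesssim r+e^{-\lambda'n}\lesssim r$. So all these $\rho_a$ are at distance $\lesssim r$ from a
single orbit segment of bounded length. By \eqref{tube} and \eqref{pressure},
\[
\int_{\mathcal C}f_+f_-\lesssim h^{-1/2-\eps}\Big(\sum_{\sigma\in\mathcal S}J_n(\sigma)^{-1/2}\Big)^2
+h^{L-C}\le h^{-1/2-O(\eps)}e^{N\Pres(1/2)},
\]
provided that $L$ is large.
\end{proof}

Take $w^2=f_+/f_-$, which is polynomially bounded above and below. Lemma~\ref{l:rank} gives
\begin{equation}\label{second}
\mathcal I(w)\le h^{1-O(\eps)}e^{2\gamma N}\Big(\int_{\mathcal C}f_+f_-\Big)^2
\le h^{-(2\gamma+2\Pres(1/2))/\lambda'-O(\eps)} .
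\end{equation}

\subsection{End of the proof of Theorem \ref{th:HS}}
We use the construction which corresponds to the smallest exponent in \eqref{m}. For the first
exponent, we take $c$ close to $0$ in \eqref{first}. For the second, we take $c$ close to $1/\Lambda$
in \eqref{first}. For the third, we take $\lambda'$ close to $\lambda$ in \eqref{second}.

In each case, $\mathcal I(w)\le h^{-m(\gamma)-O(\eps)}$. By Lemma~\ref{l:red} and \eqref{Ab}, the third
part of Theorem~\ref{th:HS} follows after decreasing $\eps$.\qed

\appendix
\section{Review of coherent states}\label{app}

\subsubsection*{Resolution of the identity}
Take finitely many charts, and real cutoffs $\kappa_j$ supported in them, with $\sum\kappa_j^2\le1$
everywhere and $\sum\kappa_j^2=1$ near $\supp\chi_1$. We identify functions with half-densities. For
$a=(j,y,\zeta)$, let $\rho_a\in T^*X$ be the point with coordinates $(y,\zeta)$ in the $j$-th chart,
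and put
\[
\varphi_a(x)=\kappa_j(x)(\pi h)^{-d/4}e^{(i\zeta\cdot(x-y)-|x-y|^2/2)/h}.
\]
The set $\mathcal A$ consists of the $a$ such that $y$ lies in a fixed compact neighborhood of
$\supp\kappa_j$ and $1/2\le p(\rho_a)\le2$. It carries the measure $da=(2\pi h)^{-d}dy\,d\zeta$, of
total mass $O(h^{-d})$.

Let $\FT f(a)=\langle f,\varphi_a\rangle$. The FBI inversion formula \cite[Chapter 13]{Zwo12} shows
that $\|\FT\|\le1$, and that
\begin{equation}\label{W1}
\FT^*\FT=I+O(h^\infty)\quad\text{microlocally near }\{x\in\supp\chi_1,\ 2/3\le p\le3/2\}.
\end{equation}
Direct computation and Egorov's theorem give, uniformly for $s\in[1,2]$,
\begin{equation}\label{W2}
\begin{gathered}
\|(P-p(\rho_a))^k\varphi_a\|\le C_kh^{k/2},\\
\langle M_s\varphi_a,\varphi_{a'}\rangle=O(h^\infty)\quad\text{if }d(\rho_{a'},\Phi^s\rho_a)>r .
\end{gathered}
\end{equation}

\subsubsection*{Dispersion}
\begin{lemma}\label{l:disp}
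There is $c_0>0$ with the following property. If $\sigma\in K$, $d(\rho_a,\sigma)\le h^{1/3}$,
$s\in[1,2]$, and $\tau$ is an integer with $1\le\tau\le c_0T$, then for all $a'\in\mathcal A$,
\[
|\langle M^{\tau-1}M_s\varphi_a,\varphi_{a'}\rangle|\le CJ_\tau(\sigma)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Given a symplectic matrix $S$, let $g_{\rho,S}$ denote, in a chart, the image of the standard Gaussian
under the metaplectic operator of $S$, translated to $\rho$. We use the standard propagation estimate
for Gaussians \cite{CR}, which follows from Duhamel's formula and the Taylor expansion of the symbol
along the trajectory. For bounded $t$ and $\|S\|\le h^{-1/10}$, there is a real $\vartheta$ such that
\[
U(t)g_{\rho,S}=e^{i\vartheta}g_{\Phi^t\rho,\,d\Phi^t(\rho)S}+O_{L^2}(h^{1/2}\|S\|^3).
\]
Changes of chart act in the same way. A smooth cutoff acts as multiplication by its value at $\rho$,
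with an error of the same size.

Put $t=\tau-1+s$ and $S=d\Phi^t(\rho_a)$. If $c_0$ is small, the trajectory of $\rho_a$ stays close to
that of $\sigma$ up to time $t$, and $\|S-d\Phi^t(\sigma)\|\le1$. Iterating the estimate above, we see
that $M^{\tau-1}M_s\varphi_a$ is a bounded multiple of $g_{\Phi^t\rho_a,S}$, up to an error
$O(h^{1/2}e^{C\tau})=O(h^{1/4})$. For small $c_0$, this error is less than $J_\tau(\sigma)^{-1/2}$.

Let $\mu_1\ge\dots\ge\mu_d\ge1$ be the $d$ largest singular values of $S$. Write $S$ as a diagonal
matrix between two orthogonal symplectic matrices. A one-dimensional computation then bounds the scalar
product of $g_{\Phi^t\rho_a,S}$ with any translate of the standard Gaussian by
\[
\prod_{i=1}^d\Big(\frac2{\mu_i+\mu_i^{-1}}\Big)^{1/2}\le C(\mu_1\cdots\mu_{d-1})^{-1/2}.
\]
Finally, $J_\tau(\sigma)$ is the volume expansion of a $(d-1)$-plane under $d\Phi^\tau(\sigma)$, so it
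is at most $C\mu_1\cdots\mu_{d-1}$.
\end{proof}

\end{document}
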